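\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand\Hy{\mathbb{H}}
\newcommand\Sph{\mathbb{S}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}

\begin{document}
\title{On the growth of volumes of non-compact hyperbolic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E40 (primary); 11H56, 20H15, 51M25 (secondary)}

\begin{abstract}
We show that the minimal volume of a non-compact hyperbolic $n$-orbifold, divided by the volume of the unit $n$-sphere, grows at least exponentially with $n$. No arithmeticity is assumed. In particular, the absolute value of the Euler characteristic of a non-compact hyperbolic orbifold of even dimension tends to infinity with the dimension.
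\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the volumes of hyperbolic orbifolds of large dimension. The smallest arithmetic ones were determined by Belolipetsky \cite{B1} for even $n\ge4$ and by Belolipetsky and Emery \cite{BE} for odd $n\ge5$. Their volumes grow super-exponentially with $n$. It is conjectured that this growth, like the other results of these papers, does not depend on arithmeticity (see \cite[Sec.~1]{BE} and \cite[Secs.~3 and 5]{B2}). Here we prove a growth theorem which applies to all non-compact orbifolds.

\medskip

By a \emph{hyperbolic $n$-orbifold} we mean a quotient $O=\Hy^n/\Gamma$, where $\Gamma$ is any lattice in $\Isom(\Hy^n)$. Its \emph{normalized volume} is
$$
v(O)=\Vol(O)/\Vol(\Sph^n).
$$
Up to a factor $2$, this is the normalization of Prasad's formula in which the computations of \cite{BE} are made. For even $n$ the Gauss--Bonnet theorem gives $|\chi(O)|=2v(O)$, where $\chi$ is the orbifold Euler characteristic.

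\begin{Theorem}\label{T1}
For all sufficiently large $n$, every non-compact hyperbolic $n$-orbifold $O$ satisfies
$$
\Vol(O)\;\ge\;1.14^{\,n}\,\Vol(\Sph^n).
$$
\end{Theorem}

\begin{Corollary}\
\begin{enumerate}
\item For every $x>0$ there are only finitely many non-compact hyperbolic orbifolds with $v(O)\le x$, in all dimensions $n\ge4$ taken together.
\item For large $n$, every non-compact hyperbolic $n$-manifold $M$ of finite volume satisfies $|\Isom(M)|\le1.14^{-n}\,v(M)$. If $n$ is also even, then $|\chi(M)|\ge 2\cdot1.14^{\,n}\,|\Isom(M)|$.
\end{enumerate}
\end{Corollary}

The first assertion removes the arithmeticity assumption from the finiteness theorem of Borel and Prasad \cite{BP} in the case of non-uniform hyperbolic lattices.

As far as we know, all earlier lower bounds for $v(O)$ that hold for every non-compact orbifold tend to zero. Note that $\Vol(\Sph^n)=n^{-n/2+o(n)}$. The bound of Adeboye and Wei \cite{AW}, which also covers compact orbifolds, has the form $\Vol(O)\ge\exp(-Cn^2\log n)$. For non-compact manifolds, the bound of Kellerhals \cite{K} recorded in \cite[Sec.~5]{B2} has the form $n^{-n+o(n)}$.

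The closest earlier work is the horoball packing method of Meyerhoff \cite{Mey}, Kellerhals \cite{K} and Hild \cite{H}, and it is our starting point. Suppose that $O$ has a cusp with point group $\Phi$. If the packing estimates of Kabatiansky--Levenshtein \cite{KL} and Cohn--Zhao \cite{CZ} are inserted in this method, the result is
\begin{equation}\label{eq:naive}
v(O)\;\ge\;2^{(0.198-o(1))n}\,/\,|\Phi| .
\end{equation}
So Theorem~\ref{T1} is immediate when $\Phi$ is trivial. But $|\Phi|$ can be as large as $2^{n-1}(n-1)!$, and then \eqref{eq:naive} gives only $v(O)\ge n^{-n+o(n)}$. The main point of the paper is that a large point group never makes an orbifold small. It forces either a very sparse translation lattice or the presence in $\Gamma$ of many commuting rotations of order three. Each of these compensates for the factor $|\Phi|$.

When there are enough rotations, the same argument gives super-exponential growth of the volume itself.

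\begin{Theorem}\label{T2}
For every $\varepsilon>0$ there is $c>0$ such that the following holds for large $n$. If a hyperbolic $n$-orbifold $O$ has a cusp whose point group has order at least $n^{(1/2+\varepsilon)n}$, then $\Vol(O)\ge e^{cn^2}$.
\end{Theorem}

\begin{Theorem}\label{T3}
There is $c>0$ such that the following holds for large $n$. If $O=\Hy^n/\Gamma$ is compact and $\Gamma$ contains an alternating group $A_m$ with $m\ge n-n/\log n$, then $\Vol(O)\ge e^{cn^2}$.
\end{Theorem}

The minimal orbifolds of \cite{BE} are commensurable with the quotients by the unit groups of forms $ax_0^2+x_1^2+\dots+x_n^2$, and these groups contain the symmetric group $S_n$. Theorems~\ref{T2} and~\ref{T3} show that symmetry of this size is by itself a cause of super-exponential growth.

These results do not settle the conjecture. Theorem~\ref{T1} does not show that $\Vol(O)$ itself tends to infinity, and we obtain nothing for a general compact orbifold. The proofs of Theorems~\ref{T1} and~\ref{T2} depend on the classification of finite simple groups. We have not computed the dimension from which the bounds hold.

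\medskip

The paper is organized as follows. Section~\ref{sec:prelim} contains the packing estimates. In Section~\ref{sec:groups} we show that large alternating composition factors of a point group give rotations of order three with small support. In Section~\ref{sec:lattices} we compare the order of the point group with the determinant of the translation lattice. Section~\ref{sec:rotations} turns the rotations into volume. Theorem~\ref{T1} is proved in Section~\ref{sec:proof1}, and Theorems~\ref{T2} and~\ref{T3} in Section~\ref{sec:proof23}.

\section{Preliminaries on cusps and packings}\label{sec:prelim}

\subsection{}
Throughout, $n$ is large and $d=n-1$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. The symbol $o(x)$ denotes $x$ times a quantity which tends to $0$ as $n\to\infty$, uniformly in all other data.

The \emph{support} of a linear isometry $a$ is the image of $a-1$, and its \emph{rank} is the dimension of the support. The support and rank of a Euclidean motion are those of its linear part. For a Euclidean lattice $\Lambda$ we write $\Lambda^*$ for the dual lattice, $\det\Lambda$ for the covolume in its span, and $\min\Lambda$ for the length of a shortest non-zero vector. The zero lattice has determinant $1$.

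Let $\beta_s=\pi^{s/2}/(s/2)!$ be the volume of the unit ball of $\R^s$. Then $\Vol(\Sph^n)=2\pi\beta_d$. The function $(x!)^{1/x}$ is increasing and is at least $x/e$, and $2\pi e<18$. Hence
\begin{equation}\label{eq:beta}
\beta_s\ge\beta_d\,(d/18)^{(d-s)/2}\qquad(0\le s\le d).
\end{equation}

\subsection{}
Let $A(n,\theta)$ be the maximal number of unit vectors in $\R^n$ with pairwise angles at least $\theta$, and put $\kappa=0.599$. We use two bounds of Kabatiansky and Levenshtein \cite{KL} (see also \cite[Sec.~2]{CZ}). The first is that, for a suitable fixed angle $\theta$,
\begin{equation}\label{eq:code}
A(n,\theta)\sin^{n-1}(\theta/2)\le C\,2^{-\kappa n}.
\end{equation}
The second is that a sphere packing of $\R^s$ has density at most $C\,2^{-\kappa s}$. For a lattice of rank $s$ with $\min\Lambda\ge1$ it gives
\begin{equation}\label{eq:pack}
\det\Lambda\ge c\,2^{-(1-\kappa)s}\beta_s .
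\end{equation}

\subsection{}\label{ss:cusp}
We refer to \cite{Rat} for the standard facts about cusps and elementary groups. Let $\eta$ be a parabolic fixed point of $\Gamma$. Place it at infinity in the upper half-space $\{(x,t):x\in\R^d,\ t>0\}$. Its stabilizer $\Delta$ is a crystallographic group of $\R^d$. We denote by $\Lambda$ its lattice of translations and by $\Phi=\Delta/\Lambda$ its \emph{point group}. We always scale the coordinates so that $\min\Lambda=1$, and we call $B_\eta=\{t>1\}$ the \emph{canonical horoball} at $\eta$. Clearly $\gamma B_\eta=B_{\gamma\eta}$ for $\gamma\in\Gamma$.

Canonical horoballs with different centers are disjoint. Indeed, let the centers be $\infty$ and $0$. Let $u$ be a shortest translation vector at $\infty$, and let $u'$ be the corresponding vector at $0$, read after inversion in the unit sphere. Then $B_0$ has Euclidean diameter $1/|u'|$. The two translations preserve a plane containing $u$ and $u'$. Identifying it with $\C$, they act as $z\mapsto z+u$ and $z\mapsto z/(\bar u'z+1)$. The Shimizu--Leutbecher lemma gives $|u'|=|uu'|\ge1$, as required.

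The next lemma is the horoball version of the argument of Cohn and Zhao \cite{CZ}.

\begin{lemma}\label{lem:horo}
We have $\displaystyle\Vol(O)\ge c\,2^{\kappa n}\,\frac{\det\Lambda}{d\,|\Phi|}$.
\end{lemma}

\begin{proof}
For $\eta'\in\Gamma\eta$ let $t_{\eta'}(x)$ be the height of $x\in\Hy^n$ in the coordinates attached to $\eta'$. In the hyperboloid model we have $1/t_{\eta'}(x)=-\langle x,p_{\eta'}\rangle$ for a null vector $p_{\eta'}$. Disjointness of the horoballs means that $-\langle p_{\eta'},p_{\eta''}\rangle\ge2$ for $\eta'\ne\eta''$. If $\phi$ is the angle at $x$ between $\eta'$ and $\eta''$, then
$$
-\langle p_{\eta'},p_{\eta''}\rangle=\frac{1-\cos\phi}{t_{\eta'}(x)\,t_{\eta''}(x)} .
$$
Thus $\sin^2(\phi/2)\ge t_{\eta'}(x)\,t_{\eta''}(x)$. It follows that the number of $\eta'$ with $t_{\eta'}(x)>\sin(\theta/2)$ is at most $A(n,\theta)$. The integral of this number over $O$ is the volume of $\{t>\sin(\theta/2)\}/\Delta$, which equals $\sin^{-d}(\theta/2)\det\Lambda/(d\,|\Phi|)$. Now apply \eqref{eq:code}.
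\end{proof}

\section{Alternating factors of finite linear groups}\label{sec:groups}

\subsection{}
Let $D_m$ be the irreducible summand of dimension $m-1$ of the permutation module $\C^m$ of $S_m$. We will use the following results.
\begin{enumerate}
\item[(F1)] For $k\ge71$, a finite subgroup of $\GL_k(\C)$ has an abelian normal subgroup of index at most $(k+1)!$ \cite{C1}. Hence the bound $(k+71)!$ holds for every $k$, and such a group has no composition factor $A_m$ with $m\ge k+72$.
\item[(F2)] A primitive permutation group of degree $m$ which does not contain $A_m$ has order less than $50\,m^{\sqrt m}$ \cite{Mar}.
\item[(F3)] If a non-abelian finite simple group $S$ is not alternating and has a non-trivial complex projective representation of degree $s$, then $\log|\Aut S|\le C(\log s)^2$. This follows from the classification and the degree bounds of \cite{LS}.
\item[(F4)] For large $m$, the only non-trivial irreducible complex projective representation of $A_m$ of degree at most $m^{3/2}$ is $D_m$ \cite{Ras,Sch}.
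\end{enumerate}

We begin with primitive linear groups. The argument is the standard one (cf. \cite{C2}).

\begin{lemma}\label{lem:prim}
Let $H<\GL(X)$ be a finite irreducible primitive group, $s=\dim_\C X\ge2$, and let $Z$ be its subgroup of scalars. Then one of the following holds:
\begin{enumerate}
\item $\log[H:Z]\le Cs^{3/4}$;
\item $X=D_m\otimes\C^k$ with $m\ge7$, we have $A_m\le H\le S_m\times\GL_k(\C)$, and $\log[H:Z]\le m\log m+Cs^{3/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By primitivity, $X$ is isotypic for every normal subgroup of $H$. In particular, abelian normal subgroups are scalar. Let $F$ be the Fitting subgroup and $E=E_1\cdots E_b$ the product of the components of $H$. The centralizer of $FE$ is its center, so it equals $Z$. It is therefore enough to count the automorphisms of $F$ and of $E$ induced by $H$.

The group $F$ has class at most $2$. Otherwise the next to last non-trivial term of its lower central series would be abelian and not central. Hence every $f\in F\setminus Z$ is conjugate to $zf$ for a scalar $z\ne1$, and $\tr f=0$. This gives $|Z|s^2=\sum_{f\in F}|\tr f|^2\ge|F|$. So $F/Z$ has order at most $s^2$ and needs at most $2\log_2s$ generators. The automorphisms of $F$ which are trivial on $Z$ and on $F/Z$ form the group $\Hom(F/Z,Z)$, of order at most $s^2$. Thus $H$ induces at most $\exp(C\log^2s)$ automorphisms of $F$.

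An irreducible $E$-submodule of $X$ is a tensor product of faithful irreducible $E_j$-modules of dimensions $s_j\ge2$. So $\prod s_j\le s$ and $b\le\log_2s$. With $S_j=E_j/Z(E_j)$ we have $|\Aut E|\le b!\prod|\Aut S_j|$. By (F3) we have $\log|\Aut S_j|\le Cs^{2/3}\log s$, unless $S_j=A_m$ with $m$ large and $m-1>s^{2/3}$. If there is no such $j$, we are in case (1).

If there is such a $j$, then (F4) shows that $E_j=A_m$ and that its module is $D_m$. This $j$ is unique because $\prod s_j\le s$. So $E_j$ is normal in $H$ and $X=D_m\otimes\C^k$. As $\Aut A_m=S_m$, Schur's lemma gives $H\le S_m\times\GL_k(\C)$, and we are in case (2).
\end{proof}

An element of finite order in a point group need not lift to an element of finite order in the crystallographic group. For this reason the next proposition is stated for groups of Euclidean motions.

\begin{prop}\label{prop:structure}
Let $\Delta$ be a group of isometries of a Euclidean space $V$ whose linear parts form a finite group $G$. Suppose that the fixed space of $G$ has codimension at most $w$, and that the complex irreducible constituents of $G$ have degree at most $M$. Let $q\ge2$ be an integer. Then there are a subgroup $B\le G$ whose complex constituents have degree at most $q(q+71)$, and a possibly empty list of pairs of integers $m_i\ge q+72$, $k_i\ge1$, such that:
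\begin{enumerate}
\item $\sum(m_i-1)k_i\le w$;
\item $\log[G:B]\le\sum m_i\log m_i+Cw\,(q^{-1/4}+q^{-1}\log M)$;
\item for each $i$ the group $\Delta$ contains $\lfloor m_i/(2k_i+143)\rfloor$ elements of order $3$ and rank $2k_i$, and the supports of all these elements, for all $i$, are pairwise orthogonal.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a forest of subspaces.} We construct a forest whose nodes are subspaces $X\subset V\otimes\C$, each irreducible under its stabilizer $G_X$. The roots are the non-trivial summands in a decomposition of $V\otimes\C$ into irreducible $G$-modules. Each node is treated by one of the following rules. All choices are made for one node in each $G$-orbit and then transported by $G$.
\begin{itemize}
\item If $\dim X\le q$, we call $X$ \emph{thin} and regard it as a single \emph{block}.
\item Suppose that $\dim X>q$ and that $G_X$ is imprimitive on $X$. Write $X$ as a direct sum of $m\ge2$ subspaces of dimension $k$ which $G_X$ permutes primitively. If $k\le q$ and the permutation group contains $A_m$, we call $X$ \emph{thin}, with these subspaces as its blocks. Otherwise these subspaces are the children of $X$.
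\item Suppose that $\dim X>q$ and that $G_X$ is primitive on $X$. If case (2) of Lemma~\ref{lem:prim} holds with $k\le q$, we call $X$ \emph{thin}. Its blocks are then the $m$ coordinate summands of the larger $G_X$-module $\C^m\otimes\C^k=X\oplus\C^k$, and we call the last term $\C^k$ the \emph{extra summand}. Otherwise we call $X$ a \emph{primitive leaf}.
\end{itemize}
The terminal nodes are the thin nodes and the primitive leaves. Together with the fixed space of $G$ they give a direct decomposition of $V\otimes\C$. We call a thin node \emph{long} if it has at least $q+72$ blocks.

Let $K$ consist of the elements of $G$ which preserve every node, act by scalars on every primitive leaf, and induce even permutations of the blocks of every long node. This is a normal subgroup, and we now bound its index.

If $X$ is not thin, let $\ell(X)$ be the logarithm of the order of the group induced by $G_X$ on the children of $X$, or on the projective space of $X$ if $X$ is a leaf. By (F2) and Lemma~\ref{lem:prim},
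$$
\ell(X)\le\dim X\cdot\bigl(C(\dim X)^{-1/4}+2q^{-1}\log m_X\bigr).
$$
Here $m_X$ is the number of children. For a leaf it is $1$ or $m$, according to the case of Lemma~\ref{lem:prim}. The second term accounts for the alternating groups, for which $k>q$ because $X$ is not thin.

Consider a path from a terminal node to a root. The dimensions of its non-thin nodes exceed $q$ and at least double at each step, and the product of their numbers $m_X$ is at most $M$. The dimension of a node is the sum of the dimensions of the terminal nodes below it. Finally, there are at most $w/q$ long nodes. Hence
\begin{equation}\label{eq:indexK}
\log[G:K]\le\sum_X\ell(X)+w/q\le Cw\,(q^{-1/4}+q^{-1}\log M).
\end{equation}

\emph{Step 2: the pairs $(m_i,k_i)$.} The action on the blocks of the long nodes gives a homomorphism $\pi$ from $K$ to a product of simple alternating groups. Put $B=\ker\pi$. The constituents of $B$ have degree $1$ on the primitive leaves, at most $q$ on the long nodes, and at most $q(q+71)$ on the other thin nodes.

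Since $K$ is normal in $G$, each coordinate of $\pi$ is trivial or surjective. A subdirect product of non-abelian simple groups is a direct product of diagonal subgroups. So $\pi(K)=\prod A_{m_i}$, where the $i$-th factor acts diagonally on a set of long nodes with $m_i$ blocks each, and these sets are disjoint. Let $k_i$ be the sum of the block dimensions of the nodes in the $i$-th set. Then (1) is clear, and (2) follows from \eqref{eq:indexK}.

\emph{Step 3: the rotations.} We use the following remark twice. Suppose that a group maps onto a non-abelian simple group $A$. Suppose also that it acts on finitely many affine spaces, each time with a finite group of linear parts which has no composition factor $A$. Then the common kernel of these actions still maps onto $A$. Indeed, the quotient by this kernel has an abelian normal subgroup with a finite quotient without composition factor $A$, so it cannot map onto $A$.

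Fix $i$ and write $(m,k)=(m_i,k_i)$. Let $\Delta'\le\Delta$ be the preimage of the $i$-th factor, with its projection $\sigma:\Delta'\to A_m$. Since $\Aut A_m=S_m$, we can number the blocks of the nodes in the $i$-th set so that all are permuted through $\sigma$. Let $Y_j$ be the sum of their $j$-th blocks, so that $\dim Y_j=k$. Add to $V\otimes\C$ the extra summands of these nodes, and let $\Delta'$ act on them linearly. We obtain a faithful affine action of $\Delta'$ on
$$
Y_1\times\dots\times Y_m\times R_1\times\dots\times R_u ,
$$
where the $R_l$ are the other terminal nodes and the fixed space of $G$.

The linear action of $\Delta'$ on each $R_l$ has no composition factor $A_m$. On a primitive leaf it is scalar. On a thin node it permutes blocks of dimension at most $q$ through a group of order at most $(q+71)!$, so (F1) applies. By the remark, the subgroup $N$ acting trivially on all the $R_l$ maps onto $A_m$.

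Let $I\subset\{1,\dots,m\}$ have $k+72$ elements. The group $N\cap\sigma^{-1}(\Alt I)$ acts on each $Y_j$ with $j\notin I$. By (F1) and the remark, its subgroup $N_I$ acting trivially on all these $Y_j$ maps onto $\Alt I$.

We finish with the classical commutator construction of a $3$-cycle. Take two such sets with $I\cap I'=\{j\}$, and take $x\in N_I$ and $y\in N_{I'}$ which both move $j$. The group $N$ acts faithfully on the disjoint union of $Y_1,\dots,Y_m$. Let $\tau$ be the involution of this union which exchanges $Y_j$ and $xY_j$ by means of $x$ and fixes the rest. Then $xyx^{-1}=\tau y\tau$, and so
$$
g=xyx^{-1}y^{-1}=\tau\cdot y\tau y^{-1}.
$$
The involution $y\tau y^{-1}$ exchanges $yY_j$ and $xY_j$. Hence $g$ has order $3$, permutes $Y_j$, $xY_j$, $yY_j$ cyclically, and is the identity on the other factors. Its linear part therefore has rank $2k$. An element of $S_m\times\GL_{k'}(\C)$ which is trivial on one block of $\C^m\otimes\C^{k'}$ has trivial second coordinate. So $g$ is trivial on the extra summands and has rank $2k$ on $V$.

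We can choose $\lfloor m/(2k+143)\rfloor$ disjoint sets $I\cup I'$, and we do this for every $i$. The linear part of each resulting element is trivial on the supports of the others. This means that the supports are pairwise orthogonal.
\end{proof}

\section{Estimating the order of the point group}\label{sec:lattices}

\subsection{}
We first show that a lattice with exponentially many automorphisms has a very short dual vector. Each such vector will then increase the lower bound for the determinant by a factor of almost $\sqrt d$.

\begin{lemma}\label{lem:dual}
Let $\min\Lambda\ge1$, and let $\alpha\neq0$ be an endomorphism of $\Lambda$ whose image has rank $r$. Then $\min\Lambda^*\le r\|\alpha\|$, where $\|\alpha\|$ is the operator norm.
\end{lemma}

\begin{proof}
Apply Minkowski's theorem to $\alpha\Lambda$ and to its dual. It shows that the product of their minima is at most $r$. So there is a non-zero integral linear form $\xi$ on $\alpha\Lambda$ of norm at most $r$. Then $\xi\circ\alpha$ is the required element of $\Lambda^*$.
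\end{proof}

\begin{lemma}\label{lem:elem}
Let $\Lambda$ have rank at most $d$ and $\min\Lambda\ge1$. Suppose that its isometry group $\Aut\Lambda$ contains $E\simeq\mathbb F_p^{\,r}$ with $r\ge1$, and put $t=d/r$. Then $\min\Lambda^*\le t\,4^{t+1}$.
\end{lemma}

\begin{proof}
Let $W$ be the orthogonal complement of the fixed space of $E$. Replace $E$ by a non-trivial subgroup for which the ratio of $\dim W$ to $\dim_{\mathbb F_p}E$ is minimal, and replace $t$ by this ratio. This does not increase $t$.

Write $W=\bigoplus W_\chi$, where $\chi$ runs over a set $\mathcal X$ of points of the projective space of $\Hom(E,\mathbb F_p)$, and $W_\chi\ne0$ is the sum of the constituents with kernel $\ker\chi$. Let $J\subset\mathcal X$ span a subspace of dimension $r(J)$. The subgroup annihilated by $J$ has codimension $r(J)$ in $E$ and is trivial on $W_\chi$ for $\chi\in J$. By minimality,
$$
|J|\le\sum_{\chi\in J}\dim W_\chi\le t\,r(J).
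$$
In particular $\dim W_\chi\le t$. By the matroid partition theorem \cite{Ed}, the inequalities $|J|\le t\,r(J)$ imply that $\mathcal X$ is a union of $\lceil t\rceil$ linearly independent sets.

Fix $\chi_0\in\mathcal X$ and remove it from these sets. Each of them can be split into two parts neither of which spans $\chi_0$. Indeed, if $\chi_0$ lies in its span, the unique expression for $\chi_0$ involves at least two of its members, and we separate these two. For each of the $2\lceil t\rceil$ parts choose $g\in E$ which is annihilated by that part but not by $\chi_0$. The product $\alpha$ of the maps $g-1$ is invertible on $W_{\chi_0}$. It vanishes on the other $W_\chi$ and on the fixed space. So its image has rank at most $t$, and $\|\alpha\|\le4^{\lceil t\rceil}$. Now apply Lemma~\ref{lem:dual}.
\end{proof}

\begin{prop}\label{prop:small}
Let $\Lambda_0$ be a lattice of rank at most $d$ with $\min\Lambda_0\ge1$ and $\min\Lambda_0^*>(\log d)^3$. Then $\log|\Aut\Lambda_0|=o(d)$.
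\end{prop}

\begin{proof}
Let $f(M)$ be the maximum of $d^{-1}\log|G|$ over the subgroups $G\le\Aut\Lambda_0$ whose complex constituents have degree at most $M$. We have to show that $f(d)=o(1)$.

Let $M_0\le M\le d$, where $M_0$ is a large absolute constant. Apply Proposition~\ref{prop:structure} to such a group $\Delta=G$, with $w=d$ and $q=\lceil\log M\rceil^2$. By Lemma~\ref{lem:dual}, no non-trivial automorphism of $\Lambda_0$ has rank at most $2(\log d)^2$. So for each $i$ we have $k_i>(\log d)^2$ or $m_i<2k_i+143$. Since $q\le m_i\le d+1$, in both cases $\log m_i\le Ck_i/\log M$. Hence $\sum m_i\log m_i\le Cd/\log M$. As $q(q+71)\le\sqrt M$, we get
$$
f(M)\le f(\sqrt M)+C(\log M)^{-1/2}.
$$
We iterate this inequality, starting from $M=d$. The error terms form a geometric progression, so
$$
f(d)\le f(M)+C(\log M)^{-1/2}\qquad\text{for every }M\ge M_0 .
$$
It remains to prove that $f(M)=o(1)$ for each fixed $M$.

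Let $G$ have complex constituents of degree at most $M$, and let $G_j$ be its image on a $\Q$-irreducible summand of dimension $s_j$. The complex constituents of this summand are Galois conjugate, so $G_j$ embeds in $\GL_M(\C)$. If a linear character of order $l$ of a subgroup occurs in this summand, then $\varphi(l)\le s_j$, where $\varphi$ is Euler's function, and so $l\le2s_j^2$. By (F1),
$$
|G_j|\le(M+71)!\,(2s_j^2)^M .
$$
Given $\varepsilon>0$, there is therefore $N=N(M,\varepsilon)$ such that for every $j$ we have $|G_j|\le e^{\varepsilon s_j}$ or $|G_j|\le N$. The subgroup $G'$ acting trivially on all summands of the first kind has index at most $e^{\varepsilon d}$. Its order involves only primes $p\le N$.

Let $P$ be a non-trivial Sylow $p$-subgroup of $G'$. Let $E\simeq\mathbb F_p^{\,r}$ consist of its central elements of order dividing $p$. The group $E$ is faithful on a sum of at most $r$ of the summands. Every non-trivial normal subgroup of $P$ meets $E$ non-trivially, so $P$ is faithful on this sum as well, and $|P|\le N^r$. Lemma~\ref{lem:elem} and the hypothesis on $\Lambda_0^*$ give $r=o(d)$. Thus $\log|G'|\le N\log N\cdot o(d)$. Since $\varepsilon$ is arbitrary, the proposition follows.
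\end{proof}

We now return to the groups $\Delta$, $\Lambda$ and $\Phi$ of Section~\ref{ss:cusp}.

\begin{prop}\label{prop:cusp}
There are numbers $0\le a_1,a_2\le2d$ with the following properties.
\begin{enumerate}
\item For $j=1,2$, the group $\Delta$ contains at least $a_j/300$ elements of order $3$ and rank $2j$ with pairwise orthogonal supports.
\item We have $|\Phi|\le d^{\,(d+a_1)/2+o(d)}$, and every sublattice $\Lambda'\subset\Lambda$, of any rank, satisfies
$$
\det\Lambda'/|\Phi|\ge\beta_d\,d^{-a_1/2-o(d)}.
$$
\item If $a_1,a_2<\sqrt d$, then $\det\Lambda/|\Phi|\ge\beta_d\,2^{-(1-\kappa)d-o(d)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $L=(\log d)^3$. Pass from $\Lambda$ to the common kernel of all its integral linear forms of norm at most $L$. Repeat this with the new lattice until it stops changing. The result is a $\Phi$-invariant sublattice $\Lambda_0$, of rank $d-w$ say, which has no non-zero dual vector of length at most $L$.

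For $\Lambda'\subset\Lambda$, the lattice $\Lambda'\cap\Lambda_0$ is obtained from $\Lambda'$ in at most $w$ steps. Each step passes to the kernel of a non-zero integral form of norm at most $L$, and this multiplies the determinant by at most $L$. Applying \eqref{eq:pack} and \eqref{eq:beta} to $\Lambda'\cap\Lambda_0$, we get
\begin{equation}\label{eq:det}
\det\Lambda'\ge c\,2^{-(1-\kappa)d}\beta_d\,(d/18)^{w/2}L^{-w}
= c\,2^{-(1-\kappa)d}\beta_d\,d^{\,w/2-o(w)} .
\end{equation}

Let $G\le\Phi$ be the kernel of the action on $\Lambda_0$. By Proposition~\ref{prop:small}, $\log[\Phi:G]=o(d)$. The fixed space of $G$ has codimension at most $w$. Apply Proposition~\ref{prop:structure} to the preimage of $G$ in $\Delta$, with $M=d$ and $q=\lceil\log d\rceil^2$. Let $a_j$ be the sum of those $m_i$ for which $k_i=j$. Since all $m_i$ exceed $q$, we obtain assertion (1) and the inequality $\sum m_ik_i\le w+o(w)$.

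Applying (F1) to each non-trivial constituent of $B$, we find an abelian subgroup of $B$ of index at most $\exp(Cw\log\log d)$. A finite abelian subgroup of $\GL_w(\Q)$ has order at most $e^{Cw}$, because its image on a $\Q$-irreducible summand of dimension $s$ is cyclic of order at most $2s^2$. Hence $\log|B|\le Cw\log\log d$, and
\begin{equation}\label{eq:order}
\log|\Phi|\le\Bigl(\sum m_i+o(w)\Bigr)\log d+o(d).
\end{equation}
Moreover,
$$
2\sum m_i\le\sum m_ik_i+a_1,\qquad 3\sum m_i\le\sum m_ik_i+2a_1+a_2 .
$$
The first of these inequalities, with \eqref{eq:det} and \eqref{eq:order}, gives (2). Under the hypothesis of (3), the second gives $\sum m_i\le w/3+o(w)+\sqrt d$. Then (3) follows from \eqref{eq:det} and \eqref{eq:order}, because $w/2-w/3-o(w)\ge0$.
\end{proof}

\section{Rotations of order three}\label{sec:rotations}

\subsection{}
We regard $\Gamma$ as a group of linear maps of $\R^{n,1}$. By a \emph{rotation of rank $r$} we mean an element of $\Gamma$ of order $3$ whose fixed set in $\Hy^n$ has codimension $r$. The elements in Proposition~\ref{prop:cusp}(1) are rotations of rank $2j$. Let $N_r(y,\rho)$ be the number of rotations of rank $r$ whose fixed set passes within distance $\rho$ of the point $y$.

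The idea of this section is as follows. A tube of radius $\rho$ around a fixed set has exponentially larger volume than the fixed set itself, while only few such tubes can pass through one point.

We call $y$ \emph{$R$-shallow} if it lies within distance $R$ of the boundary of some canonical horoball. Such a point has height at most $e^R$ at every cusp. If $\Gamma$ is cocompact, we agree that all points are $0$-shallow.

\begin{lemma}\label{lem:count}
There is an absolute constant $0<\rho_0\le1/100$ such that, for $\rho\le\rho_0$ and for every $R$-shallow point $y$:
\begin{enumerate}
\item $N_2(y,\rho)\le n^Ce^{2R}$;
\item if $\Gamma$ is not cocompact and $R\le\frac1{100}\log(1/\rho)$, then $N_4(y,\rho)\le n^{C\rho^{-16}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=2$ or $4$, and let $S$ be the set of rotations counted by $N_r(y,\rho)$. Take $g,g'\in S$ and put $h=g^{-1}g'$. Then $g$ and $g'$ move $y$ by at most $2\rho$, and $h$ moves it by at most $4\rho$.

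The vector $y$ and the supports of $g$ and $g'$ lie in a Lorentzian subspace $T\subset\R^{n,1}$ of dimension $9$. The group $\langle g,g'\rangle$ preserves $T$ and is trivial on $T^\perp$. By the Margulis lemma for $\Hy^8$ it is elementary if $\rho_0$ is small enough. If it preserves a geodesic, its generators fix that geodesic pointwise, since they have order $3$. So it is finite, or it is contained in the stabilizer of a cusp.

In both cases its linear parts, at a fixed point or at the cusp, form a finite group. The eigenvalues of $h$ other than $1$ are those of its linear part. They are therefore roots of unity, and there are at most $2r$ of them. Moreover, $\tr h=n+1$ only if $h$ is the identity or a translation at a cusp.

\emph{Translations.} Fix $g$, and suppose that $h$ is the translation by $u\ne0$ at a cusp $\eta'$. If $t$ is the height of $y$ at $\eta'$, then $1\le|u|\le5\rho t\le e^R$. So $t\ge20$, and $y$ and $gy$ both lie in $B_{\eta'}$. This determines $\eta'$ and shows that $g$ fixes it. Let $a$ be the linear part of $g$ at $\eta'$. From $g^3=(gh)^3=1$ we get $(1+a+a^2)u=0$, so $u$ lies in the $r$-dimensional support of $a$. This subspace contains at most $(3e^R)^r$ lattice vectors of length at most $e^R$. Hence there is a subset $S'\subset S$ with $|S|\le(3e^R)^r|S'|$ such that $\tr(g^{-1}g')\ne n+1$ for distinct $g,g'\in S'$.

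\emph{The polynomial method} (cf. \cite{DGS}). Suppose that $\tr(g^{-1}g')$ takes $b$ values on the pairs of distinct elements of $S'$. Let $P$ be the monic polynomial with these $b$ roots. The matrix $\bigl(P(\tr g^{-1}g')\bigr)_{g,g'\in S'}$ is diagonal and invertible. It is also the entrywise product of $b$ matrices of rank at most $(n+1)^2+1$. Therefore
$$
|S|\le(3e^R)^r(n+2)^{2b}.
$$
It remains to bound $b$.

\emph{Case (1).} The linear parts of $g$ and $g'$ generate a finite subgroup of $\SO(4)$. Consider its image in either factor of $\SO(4)/\{\pm1\}=\SO(3)\times\SO(3)$. This is a finite group generated by elements of order dividing $3$. So it is cyclic of order at most $3$, or $A_4$, or $A_5$. Thus the eigenvalues of $h$ have order at most $7200$, and $b\le C$.

\emph{Case (2).} Give $\R^{n,1}$ the Euclidean norm associated with $y$. An isometry which moves $y$ by $\delta$ has operator norm $e^\delta$. Put $J=\lfloor1/(4\rho)\rfloor$. The maps $h^{\pm j}$ with $0\le j\le J$ have norm at most $e$, and the space of endomorphisms of $T$ has dimension $81$. By the pigeonhole principle there is $1\le j\le J$ with $\|h^j-1\|\le C\rho^{1/81}$.

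Choose a point $z$ at depth $1$ in a canonical horoball $B_{\eta'}$ with $\dist(y,z)\le R+1$. Then $\|z\|\le e^{R+1}$, and
$$
2\cosh\dist(z,h^jz)-2\le\|h^jz-z\|^2\le C\rho^{2/81-2/100}<1
$$
if $\rho_0$ is small enough. So $\dist(z,h^jz)<1$ and $h^jz\in B_{\eta'}$, which implies that $h^j$ fixes $\eta'$. The linear part of $h^j$ then preserves a lattice and has at most $8$ eigenvalues other than $1$. Their orders $l$ satisfy $\varphi(l)\le8$, so $l\le30$. Hence the eigenvalues of $h$ have order at most $30J$. There are at most $(30J)^2$ such roots of unity, and so $b\le(30J)^{16}\le C\rho^{-16}$.
\end{proof}

\subsection{}\label{ss:flag}
Let $g_1,\dots,g_k$ be rotations of the same rank $r\le4$. Let $F_j\subset\Hy^n$ be the common fixed set of $g_1,\dots,g_j$, with $F_0=\Hy^n$. We assume that $F_k\ne\emptyset$ and that $F_j\ne F_{j-1}$ for all $j$. Let $Z$ be the centralizer of $g_1,\dots,g_k$ in $\Gamma$. Let $D\subset F_k$ be a measurable set such that each point of $F_k$ lies in $\gamma D$ for at most $\nu$ elements $\gamma\in Z$. We write $\Vol(D)$ for its volume in $F_k$.

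\begin{lemma}\label{lem:flag}
Let $\rho\le1$. Suppose that $N_r(y,\rho)\le N$ for all $y$ within distance $1+k\rho^2/2$ of $D$. Then
$$
\Vol(O)\ge\frac{\Vol(D)}{\nu}\,\prod_{j=1}^k\frac{\rho^4\exp(\rho^2\dim F_j/10)}{8N}.
$$
\end{lemma}

\begin{proof}
For $x\in\Hy^n$ let $x_j$ be its orthogonal projection to $F_j$. It is also the projection of $x_{j-1}$. Put
$$
\Omega=\{x:\ x_k\in D\ \text{ and }\ \dist(x_{j-1},x_j)\le\rho\ \text{ for }j=1,\dots,k\}.
$$
If $F_j$ has codimension $s$ in $F_{j-1}$, then $1\le s\le4$. Passing from a subset of $F_j$ to its normal tube of radius $\rho$ in $F_{j-1}$ multiplies the volume by
$$
\Vol(\Sph^{s-1})\int_0^\rho(\cosh u)^{\dim F_j}(\sinh u)^{s-1}\,du
\;\ge\;2\,(\rho/2)^4\,\bigl(\cosh(\rho/2)\bigr)^{\dim F_j}.
$$
As $\log\cosh(\rho/2)\ge\rho^2/10$, we obtain
$$
\Vol(\Omega)\ge\Vol(D)\prod_{j=1}^k\frac{\rho^4}{8}\exp(\rho^2\dim F_j/10).
$$
For $x\in\Omega$ the hyperbolic Pythagorean theorem gives $\cosh\dist(x_j,x_k)\le(\cosh\rho)^k$. So every $x_j$ lies within distance $1+k\rho^2/2$ of $D$.

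It suffices to show that each point $y\in\Hy^n$ lies in $\gamma\Omega$ for at most $\nu N^k$ elements $\gamma\in\Gamma$. For such a $\gamma$ put $h_j=\gamma g_j\gamma^{-1}$, and let $y_j$ be the projection of $y$ to $\gamma F_j$. The elements $h_1,\dots,h_{j-1}$ determine $\gamma F_{j-1}$ and hence $y_{j-1}$. The rotation $h_j$ fixes $y_j$, which is within distance $\rho$ of $y_{j-1}$. Since the function $N_r(\cdot,\rho)$ is $\Gamma$-invariant, there are at most $N$ choices for $h_j$. So there are at most $N^k$ sequences $(h_1,\dots,h_k)$.

Each sequence determines the coset $\gamma Z$ and the point $y_k$. The condition $y_k\in\gamma D$ then leaves at most $\nu$ possibilities for $\gamma$.
\end{proof}

\begin{prop}\label{prop:gain}
Suppose that the cusp group $\Delta$ contains $k$ rotations of rank $r$ with pairwise orthogonal supports. Then there is a sublattice $\Lambda'\subset\Lambda$ such that:
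\begin{enumerate}
\item if $r=2$ and $k\le n/100$, then $\displaystyle\Vol(O)\ge e^{cnk}\,\frac{\det\Lambda'}{2d\,|\Phi|}$;
\item if $r=4$ and $k\ge n^{1/5}$, then $\displaystyle\Vol(O)\ge n^{cn}\,\frac{\det\Lambda'}{2d\,|\Phi|}$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (2) we first discard some of the rotations, so that $k=\lfloor n^{1/10}\log n/2000\rfloor$. In both cases we then have $kr\le n/2$.

Because the supports are orthogonal, the rotations have a common fixed affine subspace of $\R^d$ of dimension $d-kr$. So we are in the setting of Section~\ref{ss:flag}, with $\dim F_j\ge n/2$. Let $\Lambda'$ be the sublattice fixed by all their linear parts. It has rank $d-kr$ and equals $\Lambda\cap Z$.

Let $D\subset F_k$ be the product of a fundamental parallelepiped for $\Lambda'$ with the interval $1<t<e$. Then $\Vol(D)\ge\det\Lambda'/(2d)$. Since $D\subset B_\eta$, the elements $\gamma\in Z$ for which $\gamma D$ contains a given point lie in one coset of $Z\cap\Delta$. Each coset of $\Lambda'$ contains at most one of them. So we may take $\nu=|\Phi|$. All the points $y$ considered in Lemma~\ref{lem:flag} are $R$-shallow with $R=2+k\rho^2/2$.

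In case (1) take $\rho=\rho_0$. Lemma~\ref{lem:count}(1) allows us to take $N=n^C\exp(\rho_0^2n/100)$. Each of the $k$ factors in Lemma~\ref{lem:flag} is then at least $\exp(\rho_0^2n/50)$.

In case (2) take $\rho=n^{-1/20}$. Then $R\le2+\frac1{4000}\log n\le\frac1{100}\log(1/\rho)$ for large $n$. Lemma~\ref{lem:count}(2) allows us to take $N=\exp(Cn^{4/5}\log n)$. Each of the $k$ factors is then at least $\exp(n^{9/10}/40)$, and their product is at least $n^{cn}$.
\end{proof}

\section{Proof of Theorem 1}\label{sec:proof1}

\subsection{}\label{ss:a1}
Choose a cusp of $O$, and let $a_1$ and $a_2$ be given by Proposition~\ref{prop:cusp}. Recall that $\Vol(\Sph^n)=2\pi\beta_d$.

Suppose first that $a_1\ge\sqrt d$. We apply Proposition~\ref{prop:gain}(1) with $k=\lceil a_1/300\rceil\le n/100$. Together with Proposition~\ref{prop:cusp}(2) it gives
\begin{equation}\label{eq:a1}
v(O)\ge\exp(c\,n\,a_1-Cn\log n).
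\end{equation}
This is at least $\exp(cn^{3/2})$, which exceeds $1.14^n$.

\subsection{}
Suppose next that $a_1<\sqrt d\le a_2$. Then $a_2/300\ge n^{1/5}$. Propositions~\ref{prop:gain}(2) and~\ref{prop:cusp}(2) give
$$
v(O)\ge n^{cn-o(n)},
$$
which again exceeds $1.14^n$.

\subsection{}
In the remaining case $a_1,a_2<\sqrt d$. Lemma~\ref{lem:horo} and Proposition~\ref{prop:cusp}(3) give
$$
v(O)\ge2^{\kappa n-(1-\kappa)n-o(n)}=2^{0.198\,n-o(n)}.
$$
Since $2^{0.198}>1.147$, Theorem~\ref{T1} is proved.

\subsection{}
We deduce the Corollary. By Theorem~\ref{T1}, the condition $v(O)\le x$ bounds the dimension. In each dimension $n\ge4$ there are only finitely many hyperbolic orbifolds of bounded volume, by Wang's theorem \cite{W}. This gives the first assertion. The second is Theorem~\ref{T1} for the orbifold $M/\Isom(M)$.

\section{Super-exponential growth and proofs of Theorems 2 and 3}\label{sec:proof23}

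\subsection{}
Assume that $|\Phi|\ge n^{(1/2+\varepsilon)n}$. The first inequality of Proposition~\ref{prop:cusp}(2) forces $a_1\ge\varepsilon n$ for large $n$. Theorem~\ref{T2} now follows from \eqref{eq:a1} and $\Vol(\Sph^n)\ge n^{-n}$.

\subsection{}
Let $\Gamma$ be as in Theorem~\ref{T3}. Passing to a smaller alternating group, we may assume that $m=\lceil n-n/\log n\rceil$. The group $A_m$ fixes a point of $\Hy^n$. By (F4), and because $n<2(m-1)$, the tangent space at this point is the sum of the real form of $D_m$ and a trivial module.

The $3$-cycles $g_j=(j,\,j+1,\,j+2)$, for $1\le j\le k=m-2$, are therefore rotations of rank $2$. The first $j$ of them generate $A_{j+2}$, so $\dim F_j=n-j-1$. In particular $\sum_j\dim F_j\ge n^2/3$. The dimension $f$ of $F_k$ is $\lfloor n/\log n\rfloor+1$.

The centralizer $Z$ acts on $F_k$ as a discrete group. By Schur's lemma the kernel of this action has order at most $2$. Let $D$ be the interior of a Dirichlet domain for this action, so that we may take $\nu=2$. If $D$ has infinite volume, we replace it by a subset of volume $1$. Otherwise the bound of Adeboye and Wei \cite[Theorem~0.1]{AW} applies. In either case
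$$
\Vol(D)\ge\exp(-Cf^2\log f)\ge\exp(-Cn^2/\log n).
$$
Since $\Gamma$ is cocompact, Lemma~\ref{lem:count}(1) gives $N_2(y,\rho_0)\le n^C$ for all $y$. By Lemma~\ref{lem:flag},
$$
\log\Vol(O)\ge\rho_0^2n^2/30-Cn\log n-Cn^2/\log n .
$$
This proves Theorem~\ref{T3}.

\begin{thebibliography}{DGS}

\bibitem[AW]{AW} I. Adeboye and G. Wei, \emph{On volumes of hyperbolic orbifolds}, Algebr. Geom. Topol. \textbf{12} (2012), 215--233.

\bibitem[B1]{B1} M. Belolipetsky, \emph{On volumes of arithmetic quotients of $\SO(1,n)$}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{3} (2004), 749--770; Addendum, ibid. \textbf{6} (2007), 263--268.

\bibitem[B2]{B2} M. Belolipetsky, \emph{Hyperbolic orbifolds of small volume}, Proceedings of the ICM (Seoul, 2014); arXiv:1402.5394.

\bibitem[BE]{BE} M. Belolipetsky and V. Emery, \emph{On volumes of arithmetic quotients of $\mathrm{PO}(n,1)^\circ$, $n$ odd}, Proc. London Math. Soc. (3) \textbf{105} (2012), 541--570.

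\bibitem[BP]{BP} A. Borel and G. Prasad, \emph{Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups}, Publ. Math. IH\'ES \textbf{69} (1989), 119--171.

\bibitem[CZ]{CZ} H. Cohn and Y. Zhao, \emph{Sphere packing bounds via spherical codes}, Duke Math. J. \textbf{163} (2014), 1965--2002.

\bibitem[C1]{C1} M. J. Collins, \emph{On Jordan's theorem for complex linear groups}, J. Group Theory \textbf{10} (2007), 411--423.

\bibitem[C2]{C2} M. J. Collins, \emph{Bounds for finite primitive complex linear groups}, J. Algebra \textbf{319} (2008), 759--776.

\bibitem[DGS]{DGS} P. Delsarte, J.-M. Goethals and J. J. Seidel, \emph{Spherical codes and designs}, Geom. Dedicata \textbf{6} (1977), 363--388.

\bibitem[Ed]{Ed} J. Edmonds, \emph{Minimum partition of a matroid into independent subsets}, J. Res. Nat. Bur. Standards \textbf{69B} (1965), 67--72.

\bibitem[H]{H} T. Hild, \emph{The cusped hyperbolic orbifolds of minimal volume in dimensions less than ten}, J. Algebra \textbf{313} (2007), 208--222.

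\bibitem[KL]{KL} G. A. Kabatiansky and V. I. Levenshtein, \emph{Bounds for packings on a sphere and in space}, Problems Inform. Transmission \textbf{14} (1978), 1--17.

\bibitem[K]{K} R. Kellerhals, \emph{Volumes of cusped hyperbolic manifolds}, Topology \textbf{37} (1998), 719--734.

\bibitem[LS]{LS} V. Landazuri and G. M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra \textbf{32} (1974), 418--443.

\bibitem[Mar]{Mar} A. Mar\'oti, \emph{On the orders of primitive groups}, J. Algebra \textbf{258} (2002), 631--640.

\bibitem[Mey]{Mey} R. Meyerhoff, \emph{The cusped hyperbolic $3$-orbifold of minimum volume}, Bull. Amer. Math. Soc. \textbf{13} (1985), 154--156.

\bibitem[Ras]{Ras} R. Rasala, \emph{On the minimal degrees of characters of $S_n$}, J. Algebra \textbf{45} (1977), 132--181.

\bibitem[Rat]{Rat} J. G. Ratcliffe, \emph{Foundations of hyperbolic manifolds}, 2nd ed., Graduate Texts in Mathematics 149, Springer, 2006.

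\bibitem[Sch]{Sch} I. Schur, \emph{\"Uber die Darstellung der symmetrischen und der alternierenden Gruppe durch gebrochene lineare Substitutionen}, J. Reine Angew. Math. \textbf{139} (1911), 155--250.

\bibitem[W]{W} H. C. Wang, \emph{Topics on totally discontinuous groups}, in: Symmetric spaces, Pure and Appl. Math. 8, Dekker, 1972, 459--487.

\end{thebibliography}

\end{document}
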